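\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}%
{-3ex plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fV}{\mathfrak V}
\newcommand{\Spec}{\operatorname{Spec}}
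\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title{Symplectic resolutions: birational maps\\ and real symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that any two symplectic resolutions $X\to Y$, $X'\to Y$ of a
normal complex algebraic variety are diffeomorphic. The diffeomorphism
can be chosen to preserve the real part of the holomorphic symplectic
form, and to agree with the birational map outside any given
neighborhood of the locus where that map is not an isomorphism. The
variety $Y$ is arbitrary, and the resolutions are only assumed to be
proper. This settles the topological half of a conjecture of
Fu--Namikawa and Kaledin. The other half asks for a holomorphic
deformation. We construct a formal one for affine $Y$, and we show that
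for general $Y$ this half fails, both for schemes and for complex spaces.
\end{abstract}

\tableofcontents

\section*{Introduction}

By a theorem of D.~Huybrechts \cite{H}, birational compact hyperk\"ahler
manifolds are deformation equivalent, and therefore diffeomorphic.
D.~Kaledin \cite[Theorem 1.4]{K1} found a local analogue of the first
assertion. Given two projective symplectic resolutions of an affine
variety, and assuming that a certain algebra is finitely generated, he
deformed them over $\C[[t]]$ so that their generic fibers become
isomorphic. His work and that of B.~Fu and Y.~Namikawa \cite{FN} led to
the following conjecture, recorded in \cite[Section 7.2]{F1}. Let
$X\to Y\leftarrow X'$ be two symplectic resolutions of a variety $Y$.
\begin{itemize}
\item The diagram can be deformed over a curve so that both maps become
isomorphisms on a general fiber.
\item The manifolds $X$ and $X'$ are diffeomorphic.
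\end{itemize}

Apart from the compact case, the second assertion has been known for
projective resolutions of a conical variety $Y$. Nilpotent orbit
closures of classical type and four-dimensional quotient singularities
were treated in \cite{FN,F2,F3}, and the general conical case follows
from Namikawa's theory of Poisson deformations \cite[Corollary 25]{N2}.
The $\C^*$-action is used twice there: it makes the formal deformation
converge, and it controls the resulting non-proper family at infinity.
For affine $Y$ without such an action one has a formal deformation
\cite[Section 5]{N2}, which does not by itself give a diffeomorphism.
Symplectic singularities are now known to be formally conical
\cite{XZG}, but this concerns one point of $Y$ at a time. For
non-projective resolutions the question was raised again by D.~Kaplan
and T.~Schedler \cite[Section 1.1]{KS}, who show that such resolutions
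are plentiful already for quiver varieties.

In this paper we prove the second assertion for every $Y$ and for all
proper resolutions. We prove more: $X$ and $X'$ are isomorphic as real
symplectic manifolds, and the isomorphism differs from the birational
map only near the flopping locus. We also remove the finite generation
and projectivity hypotheses from Kaledin's theorem. On the other hand,
the first assertion of the conjecture is false as stated when $Y$ is not
affine; see Proposition~\ref{examples} for the exact meaning of this.

Our proof does not address convergence at all. Over an affine piece of
$Y$, we sum the formal deformation by Borel's lemma and get two families
of smooth maps $X\to\C^q\leftarrow X'$. The isomorphism of generic
fibers says that these maps are embeddings, with bounds polynomial in
$1/t$, and that their images are $O(t^\infty)$ apart. Projecting one
image onto the other gives a map $X\to X'$. The holomorphic deformations
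over different affine pieces need not fit together. But the obstructions
to gluing the maps lie in the cohomology of sheaves of real Hamiltonians,
and these sheaves have partitions of unity.

Precise statements and a plan of the paper are given in
Section~\ref{stat}.

\section{Statements of the results.}\label{stat}

\subsection*{Notation.}
A \emph{variety} is an integral separated scheme of finite type over
$\C$; it need not be quasiprojective. Formal schemes are $t$-adic and
topologically of finite type over $\C[[t]]$. The generic fiber
$\fX_\eta$ of a formal scheme $\fX$ is a rigid analytic space over
$K=\C((t))$, see \cite{B}.

\begin{defn}
A \emph{symplectic resolution} of a normal variety $Y$ is a proper
birational morphism $\pi:X\to Y$, where $X$ is a smooth variety with a
closed non-degenerate algebraic $2$-form $\Omega$.
\end{defn}

Section~\ref{geom} collects what we need from birational geometry. In
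Section~\ref{tw} we prove the following form of Kaledin's theorem.

\begin{theorem}\label{formal}
Let $\pi:X\to Y$ be a symplectic resolution of an affine variety, and
let $\pi':X'\to Y$ be a crepant proper birational morphism from a normal
variety. Then $X\to Y\leftarrow X'$ is the special fiber of a diagram
$\fX\to\fY\leftarrow\fX'$ of flat formal schemes in which both maps are
isomorphisms on the generic fibers. If $\pi$ and $\pi'$ are projective,
this is the completion of a diagram of flat $\C[[t]]$-schemes and
projective maps that are isomorphisms over $K$.
\end{theorem}

The last sentence is \cite[Theorem 1.4]{K1} without its Condition 5.1.
That part is close to \cite[Section 5]{N2}, and for us the theorem is
mainly a step towards the next one.

Let $\pi:X\to Y$ and $\pi':X'\to Y$ be symplectic resolutions. Put
$f=\pi'^{-1}\circ\pi$, and let $X^\circ\subset X$ be the largest open
subset on which $f$ is an open embedding. We regard $X^\circ$ also as a
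subset of $X'$. Both of its complements have codimension $\geq2$, so the
form $\Omega$ on $X$ induces a symplectic form $\Omega'$ on $X'$. Put
\[
\omega=\re\Omega,\qquad \omega'=\re\Omega'.
\]
Our main result is proved in Sections~\ref{smooth} and~\ref{mainsec}.

\begin{theorem}\label{main}
Let $X$, $X'$ be symplectic resolutions of a normal variety $Y$, and let
$W\subset X$ be a neighborhood of $X\setminus X^\circ$ in the classical
topology. Then there is a diffeomorphism $\Phi:X\to X'$ such that
\[
\Phi^*\omega'=\omega,\qquad\text{and}\qquad
\Phi=f\ \text{ on }X\setminus W.
\]
The same holds for $\pi^{-1}(U)$ and $\pi'^{-1}(U)$, for every
$U\subset Y$ open in the classical topology.
\end{theorem}

In particular, the homotopy type and the integral cohomology ring of a
symplectic resolution depend only on $Y$. The neighborhood $W$ cannot be
dispensed with: a diffeomorphism equal to $f$ on all of $X^\circ$ would
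be biholomorphic.

Section~\ref{app} contains an application, in which no birational
contraction is given, and two examples.

\begin{theorem}\label{relative}
Let $X$, $X'$ be smooth symplectic varieties, projective over a
quasiprojective variety $B$, and let $f:X\dashrightarrow X'$ be a
birational map over $B$. Then $(X,\re\Omega)$ and $(X',\re f_*\Omega)$
are symplectomorphic.
\end{theorem}

When $B$ is a point, this recovers Huybrechts' diffeomorphism for
projective manifolds.

\begin{prop}\label{examples}\mbox{}
\begin{enumerate}
\item[(i)] There is a projective variety $Y$ with two projective
symplectic resolutions such that no flat deformation of
$X\to Y\leftarrow X'$ over a smooth curve, whose total spaces are
varieties, makes both maps isomorphisms on a general fiber.
\item[(ii)] There is a quasiprojective variety $Y$ with two symplectic
resolutions in the category of complex spaces such that no flat analytic
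deformation of the diagram over a disc, with proper maps, makes these
maps isomorphisms for $t\neq0$.
\end{enumerate}
\end{prop}

Part (i) contradicts the conjecture as worded in \cite{FN,F1}, although
in that example an analytic deformation does exist. We do not know
whether two algebraic resolutions always admit an analytic one. We also
make no claim about Theorem~\ref{main} for resolutions that are only
complex manifolds.

\section{Geometry.}\label{geom}

\subsection{Models.}
Fix a symplectic resolution $\pi:X\to Y$. Since $K_X$ is trivial, so is
$K_Y$, and $\pi$ is crepant. Hence $Y$ has canonical singularities, so
they are rational and Cohen--Macaulay \cite[Section 5.1]{KM}. The map
$\pi$ is semismall (\cite[Proposition 1.2]{K1}; see
\cite[Theorem 3.2]{F1} for proper maps). We only use one consequence: no
divisor in $X$ is mapped into a subset of codimension $\geq3$.

By a \emph{model} of $Y$ we mean a $\Q$-factorial terminal variety $V$
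with a crepant proper birational morphism $V\to Y$. Symplectic
resolutions are models. Every normal variety that is proper, birational
and crepant over $Y$ is dominated by a model projective over it
(\cite[Corollary 1.4.3]{BCHM}, \cite[Theorem 1.33]{Ko}).

The prime divisors on a model are exactly the divisorial valuations of
discrepancy zero over $Y$. So all models are isomorphic in codimension
one, and we identify their divisor class groups. It also follows that
$\Omega$ induces a symplectic form on the smooth locus of any model $V$,
and a Poisson bracket on $\cO_V$. If $Y$ is affine, then
$H^i(V,\cO_V)=0$ for $i>0$, because $V$ and $Y$ have rational
singularities.

\begin{lemma}\label{common}
Let $Y$ be affine, let $V$ be a model, and let $V^\circ$ be the largest
common open subset of $X$ and $V$. Then $H^1(V^\circ,\cO)=0$.
\end{lemma}

\begin{proof}
Terminal varieties are regular in codimension two. Over the local ring
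of a point of codimension $\leq2$ in $Y$, both $X$ and $V$ are therefore
regular and crepant, so both are the minimal resolution. Thus $V^\circ$
contains $X^*=\pi^{-1}(Y\setminus Z)$ for a closed subset $Z$ of
codimension $\geq3$ (compare \cite[Lemma 2.4]{K1}). As $Y$ is affine,
with rational Cohen--Macaulay singularities,
\[
H^1(X^*,\cO)=H^1(Y\setminus Z,\cO)=H^2_Z(Y,\cO)=0.
\]
By semismallness $X\setminus X^*$ has codimension $\geq2$ in the smooth
variety $X$. Hence $H^1(V^\circ,\cO)\to H^1(X^*,\cO)$ is injective.
\end{proof}

\subsection{Line bundles.}
A proper resolution need not have a relatively ample line bundle. We use
the following substitute.

\begin{lemma}\label{bundles}
There are line bundles $L_1,\dots,L_r$ on $X$ with these properties.
\begin{enumerate}
\item[(i)] For each $x\in X$ there are an index $k$ and global sections
$s_0,\dots,s_l$ of $L_k$ such that $s_0(x)\neq0$ and the functions
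$s_j/s_0$ define a locally closed embedding of a Zariski neighborhood of
$x$ into $\mathbb A^l$.
\item[(ii)] For each $k$, every affine open subset of $Y$ has a
projective model $V_k$ on which $L_k$ is nef.
\end{enumerate}
Both properties survive if the $L_k$ are replaced by positive powers.
\end{lemma}

\begin{proof}
Cover $X$ by affine open subsets $U_1,\dots,U_r$. Let $u_1,\dots,u_l$
generate the algebra $\cO(U_k)$, and let $D$ be the smallest effective
divisor on $X$ that bounds their poles. Put $L_k=\cO(D)$. The sections
$1,u_1,\dots,u_l$ give (i) on $U_k$, and they have no common zero in
codimension one.

For (ii), take any projective model $V$ of the affine open set, and run
the relative minimal model program with scaling for the klt pair
$(V,\varepsilon D)$. It terminates with a variety on which $D$ is nef
\cite[Corollary 1.4.2]{BCHM}. A contracted divisor would be covered by
$D$-negative curves, so it would be a fixed component of $|D|$. Hence
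all steps are flops, and the result is a model.

For a power $L_k^m$, use the sections $s_0^{m-1}s_j$ in (i).
\end{proof}

In each proof below only finitely many models occur. Passing to powers,
we assume that all the $L_k$ are line bundles on all of them. We also
fix \emph{real} numbers $a_1,\dots,a_r$ that are linearly independent
over $\Q$.

\section{Twistor deformations.}\label{tw}

In this section $Y$ is affine. We deform in the direction
$\sum a_kc_1(L_k)$. For one line bundle this is Kaledin's twistor
deformation, in the version of \cite{K2}. We describe it by a torsor,
because this will make the passage to $C^\infty$ functions immediate.

\subsection{The construction.}
The next lemma is a form of Moser's argument. It holds for a smooth
symplectic variety and for a real symplectic manifold, with $t$ a formal
variable. In the real case it also holds for germs along $t=0$ of smooth
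objects on $M\times\R$. Forms and their pullbacks are taken on the total
space, so they may involve $dt$.

\begin{lemma}\label{moser}
Let $(M,\sigma_0)$ be symplectic, and let $\sigma$ be a closed $2$-form
on the product of $M$ with the $t$-line that restricts to $\sigma_0$ at
$t=0$. There is a unique automorphism $\gamma$ of the product that fixes
$t$, is the identity at $t=0$, and transforms $\sigma_0$ into $\sigma$.
\end{lemma}

\begin{proof}
The kernel of $\sigma$ is spanned by a unique vector field
$\partial_t+v$ with $v$ tangent to $M$. The automorphism has to
transform $\partial_t$ into this field, and exactly one does so; it is
given by the flow of the field. Its inverse transforms $\sigma$ into a
closed form whose contraction with $\partial_t$ vanishes. Such a form is
independent of $t$, so it equals $\sigma_0$.
\end{proof}

Let $V$ be a model. For a section $g=(g_1,\dots,g_r)$ of
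$(\cO_V[[t]]^*)^r$, Lemma~\ref{moser} gives a unique $\C[[t]]$-linear
automorphism $\gamma$ of $\cO_V[[t]]$, trivial modulo $t$, such that
\begin{equation}\label{defE}
\gamma(\Omega)=\Omega+dt\wedge\sum_k a_k\,d\log g_k.
\end{equation}
It is first defined on the smooth locus, and extends by normality. The
pairs $(\gamma,g)$ form a Zariski sheaf of groups $\cE$, with product
\[
(\gamma,g)(\gamma',g')=(\gamma\gamma',\,g\,\gamma(g')).
\]
For $p\geq1$ let $\cE_p$ be the subgroup where $g\equiv1\bmod t^p$. On
it $\gamma$ is trivial modulo $t^{p+1}$. Therefore
$\cE/\cE_1=(\cO_V^*)^r$, the quotient $\cE_p/\cE_{p+1}=\cO_V^r$ is
central in $\cE/\cE_{p+1}$, and $\cE$ is complete for this filtration.

\begin{defn}
A \emph{twistor torsor} on an open subset of a model is a lifting of the
$(\cO^*)^r$-torsor of frames of $(L_1,\dots,L_r)$ to an $\cE$-torsor.
\end{defn}

Lift a cocycle on an affine cover one step of the filtration at a time.
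The obstruction to each step lies in $H^2(\cO)^r$, and the obstruction
to lifting an isomorphism lies in $H^1(\cO)^r$. So twistor torsors exist
if $H^2(\cO)=0$, and any two are isomorphic if $H^1(\cO)=0$.

Let $P$ be a twistor torsor on $V$. Twisting $\cO_V[[t]]$ by $P$, with
$\cE$ acting through $\gamma$, gives a flat formal Poisson deformation
$\fV$ of $V$. Twisting it by the action $s\mapsto g_k\gamma(s)$ gives a
line bundle $\cL_k$ on $\fV$ that extends $L_k$. A local section $e$ of
$P$, which we call a \emph{chart}, determines an isomorphism
$e:\cO_V[[t]]\to\cO_{\fV}$, frames $e_k$ of the $\cL_k$, and a closed
form $\Omega_e=e(\Omega)$. By \eqref{defE}, two charts satisfy
\begin{equation}\label{jump}
\Omega_{e'}-\Omega_e=dt\wedge\sum_k a_k\,d\log(e'_k/e_k).
\end{equation}

\subsection{Comparison of models.}
Fix a twistor torsor $P$ on $X$. Let $\fX$ be the associated
deformation, and put $A=H^0(\fX,\cO)$. This algebra is complete and has
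no $t$-torsion, and $A/tA=\cO(Y)$ because $H^1(X,\cO)=0$. So
$\fY=\Spf A$ is a flat deformation of $Y$, and $\fX\to\fY$ is proper.

\begin{lemma}\label{triple}
Let $V$ be a model. There are a twistor torsor $P'$ on $V$ and an
isomorphism $\iota:P\to P'$ over $V^\circ$. The triple $(P,P',\iota)$ is
unique up to isomorphism. It gives identifications $H^0(\fV,\cO)=A$ of
Poisson algebras and $H^0(\fV,\cL_k)=H^0(\fX,\cL_k)$.
\end{lemma}

\begin{proof}
The torsor $P'$ exists since $H^2(V,\cO)=0$, and $\iota$ exists by
Lemma~\ref{common}. On a normal variety, sections of $\cO[[t]]$ and of
$\cE$ extend uniquely across closed subsets of codimension $\geq2$. This
gives the two identifications. Given a second triple, choose an
isomorphism between the torsors on $X$. It induces an isomorphism
between the other two torsors over $V^\circ$, and that extends to $V$.
\end{proof}

\begin{lemma}\label{lift}
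The map $H^0(\fX,\cL_k)\to H^0(X,L_k)$ is surjective for every $k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{triple} we may replace $X$ by the model $V_k$ of
Lemma~\ref{bundles}. There $H^1(V_k,L_k)=0$ by the relative
Kawamata--Viehweg theorem, so sections lift order by order.
\end{proof}

\subsection{The generic fiber.}
The argument with curves in the next proof goes back to Fujiki; compare
\cite[Proposition 4.6]{K1}. Without projectivity we first have to
produce a curve of non-zero degree.

\begin{prop}\label{generic}
The map $\fX_\eta\to\fY_\eta$ is an isomorphism.
\end{prop}

\begin{proof}
This map is proper \cite{L}. If its fibers are finite, it is finite
\cite[9.6.3]{BGR}, and then it is an isomorphism because
$H^0(\fX_\eta,\cO)=A[1/t]$. Suppose that some fiber is infinite. Choose
in it a reduced irreducible closed analytic subset $C$ of the smallest
possible positive dimension, and a point $c\in C$.

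Apply Lemma~\ref{bundles}(i) to the specialization of $c$, and lift the
sections $s_j$ to $\cL_k$ by Lemma~\ref{lift}. The functions
$w_j=s_j/s_0$ embed a neighborhood of $c$ in $\fX_\eta$ into a polydisc.
Let $Q_j$ be the minimal polynomial of $w_j(c)$ over $K$, of degree
$d_j$. Then $s_0^{d_j}Q_j(w_j)$ is a global section of $\cL_k^{d_j}$ on
$\fX_\eta$, and $c$ is an isolated common zero of these sections. So one
of them vanishes at $c$ but not on all of $C$. Its zero set in $C$ has
dimension $\dim C-1$. By minimality $C$ is a curve, and
$\deg\cL_k|_C>0$.

Replace $C$ by its normalization. This is a smooth proper rigid curve,
hence a projective curve over $K$ \cite{FM}. The sheaf of continuous
differentials of $C$ over $\C$ is an extension of $\Omega^1_{C/K}$ by
$\cO_C\,dt$. Its second exterior power is thus
$dt\wedge\Omega^1_{C/K}$. So for each chart $e$ the pullback of
$\Omega_e$ to $C$ is $dt\wedge\alpha_e$, for a unique local section
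$\alpha_e$ of $\Omega^1_{C/K}$. By \eqref{jump},
\[
\alpha_{e'}-\alpha_e=\sum_j a_j\,d\log(e'_j/e_j).
\]
Hence $\sum a_jc_1(\cL_j)=0$ in $H^1(C,\Omega^1_{C/K})$. Taking the
trace gives $\sum a_j\deg\cL_j|_C=0$. Since the $a_j$ are independent
over $\Q$, all these degrees vanish, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formal}]
Choose a model $V$ with a morphism $\mu:V\to X'$, taking $V=X'$ if $X'$
is smooth, and deform it by Lemma~\ref{triple}. We have
$\mu_*\cO_V=\cO_{X'}$ and $R^1\mu_*\cO_V=0$. So the sheaf
$\mu_*\cO_{\fV}$ defines a flat Poisson deformation $\fX'$ of $X'$, with
$H^0(\fX',\cO)=A$. As before, it remains to see that
$\fX'_\eta\to\fY_\eta$ has finite fibers.

By Proposition~\ref{generic}, $\fY_\eta$ is smooth of dimension
$d=\dim Y$, and its bracket is non-degenerate. Let $x\in\fX'_\eta$, and
let $u_1,\dots,u_d$ be regular parameters at its image. The derivations
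$D_i=\{u_i,-\}$ of the completed local ring $\widehat{\cO}_x$ have an
invertible matrix $(D_iu_j)$. By \cite[Theorem 30.1]{Ma} this forces
$\widehat{\cO}_x=B[[u_1,\dots,u_d]]$ for a subring $B$. As
$\dim\widehat{\cO}_x\leq d$, the ring $B$ is Artinian, so $x$ is
isolated in its fiber.

If $\pi$ and $\pi'$ are projective, ample line bundles lift to $\fX$ and
$\fX'$ because $H^2(\cO)=0$. Both are then completions of projective
$A$-schemes \cite[5.4.5]{EGA}, flat over $\C[[t]]$. Their fibers over
the closed points of $\Spec A[1/t]$ are finite. Hence over $A[1/t]$ they
are finite, with algebra of functions $A[1/t]$.
\end{proof}

\section{From power series to smooth maps.}\label{smooth}

From now on $X'$ is a symplectic resolution, and we use the classical
topology. In this section $Y$ is still affine.

\subsection{Moderate families.}
We borrow some language from Colombeau's theory of generalized
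functions, see \cite{GKOS}. A \emph{family} of functions on a manifold
$M$ is a smooth function on a set $\{(x,t):0<t<\varepsilon(x)\}$. Here
$\varepsilon$ is positive and continuous, and may be decreased at will.
All estimates refer to $t\to0$ and are uniform on compact subsets of
$M$. We write $O(t^\infty)$ for $O(t^p)$ with every $p$. A family is
\begin{itemize}
\item \emph{regular} if it extends smoothly to $t=0$;
\item \emph{moderate} if on each compact set each of its derivatives in
$(x,t)$, of order $\geq0$, is $O(t^{-p})$ for some $p$;
\item \emph{negligible} if all these derivatives are $O(t^\infty)$.
\end{itemize}
The same words apply to tensors. We write $u\approx u'$ if $u-u'$ is
negligible. A \emph{moderate map} $\phi:M\to M'$ is a family of maps
$\phi_t$ that sends each compact set into a fixed compact set for small
$t$, and whose components in a closed embedding $M'\subset\R^N$ are
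moderate. The relation $\approx$ for maps is defined by the components.
By the chain rule and the mean value theorem, composition and pullback
preserve moderateness and respect $\approx$. We call $\phi$
\emph{invertible} if it has a moderate two-sided inverse up to $\approx$.

Let $\cC$ be the sheaf $C^\infty_M[[t]]$ of real formal series, and
write $d_M$ for the differential along $M$. We need four facts.
\begin{enumerate}
\item[(M1)] A moderate family that is $O(t^\infty)$ is negligible.
Indeed, on a segment of length $s$ one has
$|u'|\leq 2s^{-1}\sup|u|+s\sup|u''|$; take for $s$ a high power of $t$,
and iterate.
\item[(M2)] Moderate functions or maps on the members of an open cover
that agree up to $\approx$ on overlaps can be glued, uniquely up to
$\approx$. Use a partition of unity, followed for maps by a tubular
retraction onto $M'\subset\R^N$.
\item[(M3)] If $M$ is connected, $u$ is moderate and $d_Mu\approx0$,
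then $u\approx u(x_0,t)$ for any $x_0\in M$. Integrate along paths.
\item[(M4)] By Borel's lemma, $\cC(M)$ is the algebra of regular
families modulo negligible ones. An $\R[[t]]$-linear automorphism of
$\cC$ that is trivial modulo $t$ is the exponential of a series of
vector fields. So it is the pullback by a regular family of maps equal
to the identity at $t=0$, and this family is unique up to $\approx$.
\end{enumerate}

\subsection{The real form of a twistor deformation.}\label{real}
On $(X,\omega)$ define the Hamiltonian field $v_u$ by
$\omega(v_u,-)=d_Xu$, and put $\{u,w\}=v_u(w)$. By Lemma~\ref{moser},
each section $h$ of $\cC$ determines an automorphism $\gamma$ of $\cC$,
trivial modulo $t$, with
\begin{equation}\label{defG}
\gamma(\omega)=\omega+dt\wedge dh.
\end{equation}
The pairs $(\gamma,h)$ form a sheaf of groups $\cG$, with product
$(\gamma\gamma',\,h+\gamma(h'))$. It acts on $\cC$ by Poisson
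automorphisms. The map $u\mapsto(v_u,\partial_tu)$ is a homomorphism
from the Lie algebra $t\cC$ to the semidirect product of vector fields
and functions. Its exponential is
\[
e^u=\Big(\exp v_u,\ \sum_{n\geq0}\frac{v_u^n(\partial_tu)}{(n+1)!}\Big)
\in\cG.
\]
If $u=\sum_{p\geq1}u_pt^p$, the coefficient of $t^{p-1}$ in the second
component is $pu_p$ plus terms depending on $u_1,\dots,u_{p-1}$. So
$u\mapsto e^u$ identifies $\cG$ with $t\cC$ under the
Campbell--Hausdorff product. In particular
\begin{equation}\label{conj}
\xi e^u\xi^{-1}=e^{\xi(u)},\qquad \xi\in\cG.
\end{equation}
The successive quotients of the $t$-adic filtration of $\cG$ are central
and equal to $C^\infty_X$. Hence every $\cG$-torsor is trivial: a
cocycle is split order by order by a partition of unity. All this
applies to $X'$ as well, and the two sheaves $\cG$ agree on $X^\circ$.

Since $t$ and the $a_k$ are real, the real part of \eqref{defE} is
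\eqref{defG} with $h=\sum a_k\log|g_k|$. This defines a homomorphism
$\cE\to\cG$. Take a triple $(P,P',\iota)$ for $X$ and $X'$ as in
Lemma~\ref{triple}, and choose global sections $\tau$, $\tau'$ of the
induced $\cG$-torsors. A chart $e$ of $P$ can be written as
$\tau\delta_e$ with $\delta_e\in\cG$. The maps $\delta_e\circ e^{-1}$ do
not depend on $e$. They define a homomorphism $\rho$, and $\tau'$
defines $\rho'$ in the same way:
\[
\rho:A\to\cC(X)\otimes\C,\qquad \rho':A\to\cC(X')\otimes\C.
\]
On $X^\circ$ we have $\tau'=\tau\xi$ for some $\xi\in\cG(X^\circ)$, and
there $\rho=\xi\circ\rho'$. The Poisson bivector of $\omega$ is
$2(\Omega^{-1}+\overline\Omega{}^{-1})$, so
\begin{equation}\label{brackets}
\{\rho(u),\rho(w)\}=2\rho(\{u,w\}),\qquad
\{\rho(u),\overline{\rho(w)}\}=0,
\end{equation}
and similarly for $\rho'$.

Choose a closed embedding $Y\subset\C^q$, and lift the coordinates to
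$z_1,\dots,z_q\in A$. These generate $A$ topologically over $\C[[t]]$.
Let
\[
F_t:X\to\C^q,\qquad F'_t:X'\to\C^q
\]
be regular families with Taylor series $\rho(z)$ and $\rho'(z)$. Then
$F_0=\pi$ and $F'_0=\pi'$. On a Zariski affine open set $V\subset X$
with a chart $e$ we have
\begin{equation}\label{chart}
F\approx F^e\circ\Delta^e.
\end{equation}
Here the regular family $\Delta^e$ represents $\delta_e$, and $F^e$
represents $e^{-1}(z)\in\cO(V)[[t]]^q$, a series with algebraic
coefficients.

\subsection{Two estimates.}
Fix Riemannian metrics on $X$ and $X'$.

\begin{lemma}\label{estimates}
Let $Q\subset X$ be compact.
\begin{enumerate}
\item[(i)] There is an $m$ such that for small $t$
\[
|dF_t(v)|\geq t^m|v|,\qquad |F_t(x)-F_t(y)|\geq t^m\dist(x,y)
\]
for all $x,y\in Q$ and $v\in T_xX$.
\item[(ii)] If $Q'\subset X'$ is a compact neighborhood of
$\pi'^{-1}(\pi(Q))$, then
\[
\sup_{x\in Q}\dist\big(F_t(x),F'_t(Q')\big)=O(t^\infty).
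\]
\end{enumerate}
The same holds with $X$ and $X'$ exchanged.
\end{lemma}

\begin{proof}
We only use that $\fX$, $\fX'$ are smooth and that
$\fX_\eta\cong\fY_\eta\cong\fX'_\eta$, so the situation is symmetric.

\emph{Step 1: nearby points.} The coherent sheaf $\Omega^1_{\fX/\fY}$
vanishes on the generic fiber, so some power $t^{m_0}$ kills it. On an
affine set $V$ with a chart $e$, every $w\in\cO(V)$ therefore satisfies
\[
t^{m_0}dw=\sum_j c_j\,d_V\,e^{-1}(z_j),\qquad c_j\in\cO(V)[[t]].
\]
Let $w$ run through generators of $\cO(V)$, and reduce modulo
$t^{m_0+1}$. On a compact subset of $V$ we get
$t^{m_0}|v|\leq C|dF^e_t(v)|+Ct^{m_0+1}|v|$. With \eqref{chart} this
gives $|dF_t(v)|\geq ct^{m_0}|v|$ near $Q$, for some $c>0$. The second
derivatives of $F_t$ are bounded. By Taylor's formula, the second
inequality of (i) thus holds with $m=m_0+1$ whenever
$\dist(x,y)\leq t^{m_0+1}$.

\emph{Step 2: sequences as points.} The following ring is a variant of
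Robinson's asymptotic numbers \cite{LR}. Fix positive numbers $t_n\to0$
and a non-principal ultrafilter on $\mathbb N$; limits and the words
``almost all'' refer to this ultrafilter. Let $R_0$ be the ring of
bounded complex sequences, modulo those that vanish for almost all $n$.
It is a valuation ring with residue field $\C$. Its completion $R$ with
respect to the element $t=(t_n)$ is again a valuation ring. It is a
$\C[[t]]$-algebra in which $t\neq0$, and $R/t^p=R_0/t^p$ for all $p$.

Non-zero finitely generated ideals of $R$ are invertible. So an
admissible blow-up of formal schemes induces a bijection on $R$-points.
By Raynaud's theorem \cite[Section 8.4]{B}, a morphism of flat formal
schemes that is an isomorphism on generic fibers becomes invertible once
admissible blow-ups are inverted. Hence we have bijections
\begin{equation}\label{points}
\fX(R)\xrightarrow{\ \sim\ }\fY(R)\xleftarrow{\ \sim\ }\fX'(R),
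\qquad\text{where }\fY(R)\subset R^q.
\end{equation}
Given $x_n\in Q$, choose an affine set $V$ with a chart $e$ around
$x=\lim x_n$. For almost all $n$ the points $\Delta^e_{t_n}(x_n)$ lie in
a compact subset of $V$. They define a point of $V(R_0)$, hence one of
$V(R)\subset\fX(R)$. This point specializes to $x$. By \eqref{chart},
its image in $R^q$ is the class of the sequence $F_{t_n}(x_n)$.

\emph{Step 3: proof of \textup{(i)}.} If (i) fails, there are $t_n\to0$
and $x_n,y_n\in Q$ with
\[
|F_{t_n}(x_n)-F_{t_n}(y_n)|<t_n^n\dist(x_n,y_n).
\]
By Step 1, $\dist(x_n,y_n)>t_n^{m_0+1}$ for large $n$. Attach $R$-points
to the two sequences, using the same chart if their limits agree. These
points have the same image in $R^q$, so they coincide by \eqref{points}.
Then the limits do agree, and the sequences $\Delta^e_{t_n}(x_n)$ and
$\Delta^e_{t_n}(y_n)$ are congruent modulo every power of $t$. In
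particular $\dist(x_n,y_n)\leq Ct_n^{m_0+2}$ for almost all $n$, a
contradiction.

\emph{Step 4: proof of \textup{(ii)}.} If (ii) fails, there are $p$,
$t_n\to0$ and $x_n\in Q$ with
$\dist(F_{t_n}(x_n),F'_{t_n}(Q'))>t_n^p$. By \eqref{points}, the class
of $F_{t_n}(x_n)$ comes from a point of $\fX'(R)$. As $R$ is local, this
point lies in $V'(R)$ for some affine $V'\subset X'$ with a chart $e'$.
Embed $V'$ as a closed subset of $\C^l$. Modulo $t^{p+1}$, the point is
represented by a bounded sequence in $\C^l$ on which generators of the
ideal of $V'$ are $O(t_n^{p+1})$ for almost all $n$. Since $V'$ is
smooth, we can move this sequence by $O(t_n^{p+1})$ to a sequence
$y_n\in V'$. Put $x'_n=(\Delta^{e'}_{t_n})^{-1}(y_n)$. Then
\[
|F'_{t_n}(x'_n)-F_{t_n}(x_n)|\leq Ct_n^{p+1}
\]
for almost all $n$. In particular $\pi'(\lim x'_n)=\pi(\lim x_n)$, so
almost all $x'_n$ lie in $Q'$. This is a contradiction.
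\end{proof}

\subsection{The local map.}
We now project one image onto the other.

\begin{prop}\label{local}
There is a moderate map $\phi:X\to X'$ with
$\phi^*\rho'(u)\approx\rho(u)$ for all $u\in A$. Moreover:
\begin{enumerate}
\item[(i)] on any open subset of $X$, it is the only moderate map to
$X'$, up to $\approx$, such that $F'\circ\phi\approx F$;
\item[(ii)] it is invertible, and $\pi'\circ\phi_t\to\pi$ uniformly on
compact sets, and likewise for the inverse;
\item[(iii)] on $X^\circ$ it is the regular family that represents $\xi$;
\item[(iv)] $\phi_t^*\omega'\approx\omega$, as families of forms on $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Uniqueness in (i) follows from Lemma~\ref{estimates}(i) for $X'$ and
from (M1). By (M2), it is then enough to solve $F'\circ\phi\approx F$ on
the interior of a compact set $Q$. Take $Q'$ as in
Lemma~\ref{estimates}(ii), and take $m$ as in Lemma~\ref{estimates}(i)
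for $Q'$. For $x\in Q$ consider the points of $Q'$ that minimize
\[
D(y)=|F'_t(y)-F_t(x)|^2.
\]
The minimum is $O(t^\infty)$. So for small $t$ the minimizers lie in a
fixed compact subset of the interior of $Q'$, and any two of them are
$O(t^\infty)$ apart. Work in finitely many coordinate charts covering
this subset. On the ball of radius $t^{2m+1}$ around a minimizer we have
$F'_t(y)-F_t(x)=O(t^{2m+1})$, so the Hessian of $D$ satisfies
\[
\operatorname{Hess}D(v,v)=2|dF'_t(v)|^2+O(t^{2m+1})|v|^2
\geq t^{2m}|v|^2.
\]
Thus the minimizer is unique and non-degenerate. Call it $\phi_t(x)$. It
is smooth in $(x,t)$ by the implicit function theorem. Differentiating
the equation $dD=0$ expresses each derivative of $\phi$ as a polynomial
in the derivatives of $F$, $F'$ and in the inverse Hessian. So $\phi$ is
moderate, and $F'\circ\phi\approx F$ by (M1).

Modulo any power of $t$, an element $u\in A$ is a polynomial in $z$ and
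$t$. Hence $\phi^*\rho'(u)-\rho(u)$ is $O(t^\infty)$, and so negligible.

The convergence in (ii) is clear from $F'\circ\phi\approx F$. By
symmetry there is $\phi':X'\to X$ with $F\circ\phi'\approx F'$. Then
$F\circ\phi'\circ\phi\approx F$, so $\phi'\circ\phi\approx\mathrm{id}$
by Lemma~\ref{estimates}(i) and (M1). The other composition is treated
in the same way. Part (iii) follows from (i) and $\rho=\xi\circ\rho'$.

By \eqref{brackets}, the brackets of the real components of $F$ are
linear combinations of real and imaginary parts of the
$\rho(\{z_i,z_j\})$. The same combinations, with $\rho'$, give the
brackets for $F'$. So the bivectors $d\phi_t(\omega^{-1})$ and
$\omega'^{-1}\circ\phi_t$ have the same image under $dF'_t$, up to
$\approx$. By Lemma~\ref{estimates}(i) they agree up to $\approx$. As
$\phi$ is invertible, this gives (iv).
\end{proof}

\section{The main theorem.}\label{mainsec}

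\subsection{Symmetries of the local map.}
Consider the sheaves on $Y$
\[
\cA=\pi_*\cC\times\pi'_*\cC,\qquad
\cK=\pi_*\cG\times\pi'_*\cG=\exp(t\cA).
\]
The first is a sheaf of Poisson algebras, and the second acts on it.

Assume for the moment that $Y$ is affine. Let $\zeta=(\xi,\phi)$ be the
pair constructed in Section~\ref{smooth}, with $\phi$ taken up to
$\approx$. By Proposition~\ref{local}(ii) and properness, $\phi$
restricts to an invertible moderate map $\pi^{-1}(U)\to\pi'^{-1}(U)$ for
every open $U\subset Y$. By (M4), an element
$(\lambda,\lambda')\in\cK(U)$ acts on such pairs over $U$ by
\[
\xi\mapsto\lambda\,\xi\,\lambda'^{-1},\qquad
\phi^*\mapsto\lambda\circ\phi^*\circ\lambda'^{-1}.
\]
This action preserves properties (ii)--(iv) of Proposition~\ref{local}.
For $U=Y$ it is the effect of replacing $\tau$, $\tau'$ by
$\tau\lambda^{-1}$, $\tau'\lambda'^{-1}$.

Let $\cB\subset\cA$ be the subsheaf of pairs $(u,u')$ with
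$u\approx\phi^*u'$. It is a sheaf of Poisson subalgebras by
Proposition~\ref{local}(iv), and it is $t$-adically closed by (M1). It
contains $(\chi\circ F,\chi\circ F')$ for every real smooth function
$\chi$ on $\C^q$.

\begin{lemma}\label{stab}
For every open $U\subset Y$, the stabilizer of $\zeta|_U$ in $\cK(U)$
consists of the elements $e^b$ with $b\in\cB(U)\cap t\cA(U)$. In
particular, it is $t$-adically closed.
\end{lemma}

\begin{proof}
Let $b=(u,u')\in t\cA(U)$. By \eqref{conj}, $e^b$ fixes $\xi$ exactly
when $u=\xi(u')$ on $X^\circ$. By Proposition~\ref{local}(iii), this
means that $w=u-\phi^*u'$ is negligible on $X^\circ$. Note also that the
subalgebra attached to the transformed map $e^b\cdot\phi$ is $e^b(\cB)$.

If $b\in\cB(U)$, then $e^b$ fixes $\xi$. It also preserves the closed
Poisson subalgebra $\cB(U)$, which contains the real components of
$(F,F')$. So it fixes $\phi$, by Proposition~\ref{local}(i).

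Conversely, let $e^b$ fix $\zeta$. Then it preserves $\cB(U)$, and so
does its logarithm $\{b,-\}$. For $(y,y')\in\cB(U)$ we get
\[
\{u,y\}\approx\phi^*\{u',y'\}\approx\{\phi^*u',y\},
\]
that is, $v_w(y)\approx0$. In particular $dF(v_w)\approx0$. By
Lemma~\ref{estimates}(i) and (M1), $d_Xw\approx0$. Since $w$ is
negligible on a dense open subset, (M3) gives $w\approx0$.
\end{proof}

\subsection{Gluing.}
Now let $Y$ be arbitrary.

\begin{prop}\label{glue}
There are $\xi\in\cG(X^\circ)$ and a moderate map $\phi:X\to X'$ with
properties \textup{(ii)--(iv)} of Proposition~\ref{local}.
\end{prop}

\begin{proof}
Choose a finite Zariski affine cover $Y=\bigcup Y_i$, and write
$Y_{ij}$, $Y_{ijl}$ for the intersections, which are affine too. Use the
same $L_k$ and $a_k$ over all of them. Section~\ref{smooth} gives a pair
$\zeta_i$ and a sheaf $\cB_i$ over each $Y_i$. By
Proposition~\ref{local}(i), the restriction of $\zeta_i$ to $Y_{ij}$ is
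the pair attached to the restricted triple and the restricted sections
$\tau$, $\tau'$. The two triples over $Y_{ij}$ are isomorphic by
Lemma~\ref{triple}, so only the sections differ. Therefore
\[
\zeta_i=\kappa_{ij}\zeta_j\quad\text{over }Y_{ij},\qquad
\kappa_{ij}\in\cK(Y_{ij}).
\]
We look for $c_i\in\cK(Y_i)$, and for $s_{ij}\in\cK(Y_{ij})$ fixing
$\zeta_j$, such that the elements
\[
n_{ij}=c_i\,\kappa_{ij}\,s_{ij}\,c_j^{-1}
\]
are all equal to $1$. As $n_{ij}$ takes $c_j\zeta_j$ to $c_i\zeta_i$,
the pairs $c_i\zeta_i$ will then glue by (M2), and so will the inverse
maps.

Take a partition of unity $\chi_l$ on $Y$ subordinate to the cover, and
smooth in the sense that it extends smoothly under local embeddings. Let
$T_l\subset Y_l$ be a neighborhood of the support of $\chi_l$ that is
closed in $Y$. Extend $\chi_l$ from $Y_j\subset\C^q$ to a smooth
function on $\C^q$ that vanishes near $Y_j\setminus T_l$, and compose it
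with the families $(F,F')$ for $Y_j$. We obtain
\[
\widetilde\chi_{lj}\in\cB_j(Y_j),\qquad
\widetilde\chi_{lj}\equiv\chi_l\bmod t,\qquad
\operatorname{supp}\widetilde\chi_{lj}\subset T_l.
\]

Start with $c_i=s_{ij}=1$ and $p=1$. Suppose that
$\log n_{ij}\equiv t^p\nu_{ij}\bmod t^{p+1}$, with $\nu_{ij}$
independent of $t$. Over $Y_{ijl}$ the element
$c_j^{-1}n_{lj}^{-1}n_{li}n_{ij}c_j$ fixes $\zeta_j$. By
Lemma~\ref{stab}, its logarithm $b_{ijl}$ is a section of $\cB_j$, and
\[
b_{ijl}\equiv t^p(\nu_{ij}+\nu_{li}-\nu_{lj})\mod t^{p+1}.
\]
Extending each summand by zero, put
\[
\mu_i=\sum_l\chi_l\,\nu_{li}\in\cA(Y_i),\qquad
b_{ij}=\sum_l\widetilde\chi_{lj}\,b_{ijl}\in\cB_j(Y_{ij}).
\]
Then $b_{ij}\equiv t^p(\nu_{ij}+\mu_i-\mu_j)\bmod t^{p+1}$. Replace
$c_i$ by $e^{t^p\mu_i}c_i$ and $s_{ij}$ by $s_{ij}e^{-b_{ij}}$. The new
$s_{ij}$ fixes $\zeta_j$ by Lemma~\ref{stab}, and the new $\log n_{ij}$
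vanishes modulo $t^{p+1}$. The corrections at this step are trivial
modulo $t^p$, so the process converges $t$-adically. The limits $s_{ij}$
fix $\zeta_j$ because the stabilizer is closed.
\end{proof}

\subsection{Removing the errors.}
Let $U\subset Y$ be open; the first assertion of Theorem~\ref{main} is
the case $U=Y$. Put
\[
M=\pi^{-1}(U),\qquad M'=\pi'^{-1}(U),\qquad M^\circ=M\cap X^\circ,
\]
and let $W\subset M$ be an open neighborhood of $M\setminus M^\circ$.
From here on, $\phi^*\omega'$ denotes the pullback by
$(x,t)\mapsto\phi_t(x)$, which may involve $dt$.

\begin{lemma}\label{exact}
There are an invertible moderate map $\phi:M\to M'$, a family of real
functions $H$ on $M$, and an open set $O$ with
$M\setminus W\subset O\subset M^\circ$, such that
\begin{equation}\label{ham}
\phi^*\omega'=\omega+dt\wedge dH,
\end{equation}
and such that $\phi_t=f$ and $H=0$ on $O$.
\end{lemma}

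\begin{proof}
Restrict the pair of Proposition~\ref{glue} to $U$, and write $\xi=e^u$.
Choose a smooth function $\chi$ on $M$ that vanishes near
$M\setminus M^\circ$ and equals $1$ on an open set
$O'\supset M\setminus W$. Act on $(\xi,\phi)$ by
$(e^{-\chi u},1)\in\cK(U)$. After this $\xi=(\gamma,h)$ is trivial on
$O'$, so that $\phi\approx f$ and $h=0$ there.

By property (iv), $\phi^*\omega'\approx\omega+dt\wedge\alpha$ for a
moderate family $\alpha$ of $1$-forms on $M$. Since $\phi^*\omega'$ is
closed, $d_M\alpha\approx0$. By property (iii) and \eqref{defG},
$\alpha\approx d_Mh$ on $M^\circ$. On a coordinate ball $B\subset M$,
the homotopy formula of the Poincar\'e lemma gives a moderate $H_B$ with
$d_MH_B\approx\alpha$. The set $B\cap M^\circ$ is connected, being the
complement of a proper analytic subset. By (M3), we can add a function
of $t$ to $H_B$ so that $H_B\approx h$ on $B\cap M^\circ$. By (M3)
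again, the $H_B$ then agree on overlaps up to $\approx$. They glue to a
moderate family $H$.

Shrink $O'$ to an open set $O\supset M\setminus W$ with
$\overline O\subset O'$. After negligible changes as in (M2), we have
$\phi_t=f$ and $H=0$ on $O$. The form
\[
\beta=\phi^*\omega'-\omega-dt\wedge dH
\]
is closed and negligible, and it vanishes over $O$. It extends smoothly
by zero to $t\leq0$. Lemma~\ref{moser} gives a germ of diffeomorphism
$\Psi(x,t)=(\psi_t(x),t)$ along $t=0$, with $\psi_0=\mathrm{id}$ and
$\Psi^*(\omega+\beta)=\omega$. It is the identity over $O$. Replace
$\phi$ and $H$ by $\phi\circ\Psi$ and $H\circ\Psi$.
\end{proof}

\subsection{Exhaustion.}
No single $\phi_t$ need be defined on all of $M$. We assemble one map by
the cut-off argument familiar from the theory of Liouville manifolds,
compare \cite[Chapter 11]{CE}.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\phi$, $H$, $O$ as in Lemma~\ref{exact}, and let $\phi'$ be a
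moderate inverse of $\phi$. By \eqref{ham}, each $\phi_t$ is symplectic
where it is defined. Both $\phi'_t\circ\phi_t$ and $\phi_t\circ\phi'_t$
tend to the identity in $C^1$ on compact sets. Hence $\phi_t$ is
injective on any given compact set for small $t$. Also, for each compact
$Q'\subset M'$ there is a compact $Q\subset M$ with
$Q'\subset\phi_t(Q)$ for small $t$.

We can therefore choose, by induction, relatively compact open sets
$M_1\Subset M_2\Subset\cdots$ that exhaust $M$, compact sets $Q'_n$ that
exhaust $M'$, and numbers $t_1>t_2>\cdots>0$ with the following
property. For $0<t\leq t_n$, both $\phi_t$ and $H_t$ are defined on
$M_{n+1}$, the map $\phi_t$ is injective there, and
\[
\phi_t(\overline M_n)\subset Q'_n\subset\phi_t(M_{n+1}).
\]

For $x\in\overline M_n$ and $t\in[t_{n+1},t_n]$ put
$x(t)=\phi_t^{-1}(\phi_{t_n}(x))\in M_{n+1}$. The map $\phi$ contracts
the curve $(x(t),t)$ to a point. So this curve is tangent to the kernel
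of the form \eqref{ham}, which means that $x(t)$ is a trajectory of the
Hamiltonian $-H_t$. These trajectories fill a compact subset of
$M_{n+1}$. Multiply $-H_t$ by a function that equals $1$ near this
subset and has compact support in $M_{n+1}$. Let $\sigma_n$ be the flow
of the product from time $t_n$ to time $t_{n+1}$. It is a
symplectomorphism of $M$ with support in $M_{n+1}$, it is the identity
on $O$, and
\[
\phi_{t_{n+1}}\circ\sigma_n=\phi_{t_n}\quad\text{on }M_n.
\]
The composition $\sigma_{n-1}\circ\dots\circ\sigma_1$ is supported in
$M_n$, so it preserves $M_n$. Hence the symplectic embeddings
\[
\Phi_n=\phi_{t_n}\circ\sigma_{n-1}\circ\dots\circ\sigma_1:M_n\to M'
\]
satisfy $\Phi_{n+1}|_{M_n}=\Phi_n$. Together they define a symplectic
embedding $\Phi:M\to M'$, equal to $f$ on $O$. It is surjective, because
$\Phi(M_{n+1})=\phi_{t_{n+1}}(M_{n+1})$ contains $Q'_n$.
\end{proof}

\section{An application and two examples.}\label{app}

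\subsection{Birational maps over a base.}
We use Namikawa's theorem \cite[Corollary 31]{N2}: if one projective
model of an affine symplectic variety is smooth, then so is any other.

\begin{proof}[Proof of Theorem~\ref{relative}]
Both varieties are minimal models over $B$, so $f$ is an isomorphism in
codimension one \cite[Corollary 3.54]{KM}. Following Kawamata \cite{Ka},
let $D$ be the transform on $X$ of a very ample divisor on $X'$, and run
the minimal model program with scaling for $(X,\varepsilon D)$ over $B$.
It ends with a variety on which $D$ is relatively nef and big, hence
relatively semiample, and the corresponding morphism has image $X'$.
Since $f$ contracts no divisor, every step is a flop and this morphism
is small. It is then an isomorphism, as $X'$ is smooth.

Thus $f$ is a composition of flops $X_i\to Y_i\leftarrow X_{i+1}$. If
$X_i$ is smooth and symplectic, so is $X_{i+1}$, by Namikawa's theorem
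applied over affine open subsets of $Y_i$. Apply Theorem~\ref{main} to
each flop.
\end{proof}

\subsection{Failure of deformation equivalence.}
In both examples the birational map is a Mukai flop.

\begin{proof}[Proof of Proposition~\ref{examples}\textup{(i)}]
Let $S\to\mathbb P^2$ be a K3 double plane of Picard rank one. The
Hilbert scheme $X=S^{[2]}$ has Picard rank two. The fibers of the double
cover form a plane $\Pi\subset X$, and its Mukai flop $X'\supset\Pi'$ is
a projective moduli space of sheaves on $S$ \cite{Mu}. Both planes
contract to a point of a projective variety $Y$. Let $\ell\subset\Pi$ be
a line.

Suppose that a deformation as in the statement exists. Complete the base
curve at the marked point, and keep the connected components that
contain the special fibers. By \cite[5.5.1]{EGA} we get a diagram
$\cX\to\cY\leftarrow\cX'$ of flat proper $\C[[t]]$-schemes. Both maps
are isomorphisms on the generic fibers, so
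$\cX\setminus\Pi\cong\cX'\setminus\Pi'$.

The scheme $\cX$ is regular. So the complement of an affine open subset
that meets $\Pi$ is an effective Cartier divisor $D_1$. It meets $\Pi$
and does not contain it, whence $D_1\cdot\ell>0$. The same construction
on $\cX'$ gives a divisor whose transform $D_2$ on $\cX$ has
$D_2\cdot\ell<0$. The restrictions of $D_1$ and $D_2$ to $X$ are
effective, and have opposite signs on $\ell$. Hence they are not
proportional, and they span $\Pic(X)\otimes\Q$.

In particular, a multiple of the class dual to $\ell$ under the
Beauville--Bogomolov form extends to a line bundle on $\cX$. By Voisin's
theorem \cite{V}, the Lagrangian plane $\Pi$ deforms over the smooth
hypersurface of the Kuranishi space of $X$ along which this line bundle
deforms. So $\Pi$ extends to all orders, and then to a flat closed
subscheme of $\cX$. The image of this subscheme in $\cY$ is proper over
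$\C[[t]]$, with a one-point special fiber, hence finite. Thus
$\cX\to\cY$ contracts a surface in the generic fiber, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{examples}\textup{(ii)}]
Let $S$ be a projective K3 surface of Picard rank one, and let
$v=(1,0,-1)$, so that $\langle v,v\rangle=2$. Let $N$ be the moduli
space of semistable sheaves with Mukai vector $3v$. By \cite{KLS} it is
a locally factorial projective symplectic variety of dimension $20$. Its
singular locus has codimension $\geq4$, so it is terminal. By the main
theorem of \cite{N1}, every flat deformation of such a variety is
locally trivial.

Let $Y\subset N$ be the complement of the locus of sums of three sheaves
of class $v$, which has codimension $8$. The singular points of $Y$ are
the sums $E_1\oplus E_2$ of stable sheaves of classes $v$ and $2v$. Here
$\dim\operatorname{Ext}^1(E_1,E_2)=4$. By formality \cite{BZ}, near such
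a point $Y$ is the product of $\C^{14}$ with the minimal nilpotent orbit
closure in $\mathfrak{sl}_4$. This closure has two resolutions by
$T^*\mathbb P^3$, with central fibers
$\mathbb P\operatorname{Ext}^1(E_1,E_2)$ and
$\mathbb P\operatorname{Ext}^1(E_2,E_1)$. The summands have different
Mukai vectors, so monodromy does not exchange the two resolutions. They
glue to two analytic symplectic resolutions of $Y$.

Let $\cY$ be a flat deformation of $Y$ over a disc, and let $j:Y\to N$
be the inclusion. Since $N$ is Cohen--Macaulay, $j_*\cO_Y=\cO_N$ and
$R^1j_*\cO_Y=0$. So $j_*(\cO_{\cY}/t^p)$ defines a flat deformation of
$N$ over $\C[t]/t^p$, which must be locally trivial. Thus $\cY$ is
trivial to every order at a singular point $y\in Y$. By Artin
approximation it is trivial near $y$, so all nearby fibers have singular
points close to $y$. On the other hand, a deformation of a resolution
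that is proper over $\cY$ has smooth fibers over a neighborhood of $y$.
It therefore cannot be isomorphic to $\cY$ over $t\neq0$.
\end{proof}

\end{document}
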